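\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\occ}{\mathrm{occ}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\oA}{\mathsf A}
\newcommand{\oB}{\mathsf B}
\newcommand{\oC}{\mathsf C}
\newcommand{\E}{\mathbb E}

\title{String Attractors are Reachable:\\ Suffixient Indexing without a Random Access Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Suffixient Array of Cenzato et al.\ finds the Maximal Exact Matches of a pattern using $\chi$ samples of a text of length $n$. It also needs a separate representation of the text, which can be asymptotically larger than the samples. We remove this requirement by proving a result on the smaller measure $\gamma\le\chi$, the size of a smallest string attractor. We show that:
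(i) every text can be stored in $O(\gamma)$ words, which is optimal and settles the question of whether $\gamma$ is reachable;
(ii) $O(\gamma)$ words support random access in $O(n^\varepsilon)$ time, for any constant $\varepsilon>0$, and finding an occurrence of a length-$m$ pattern in $O(m\log n\log\log n)$ expected time; and
(iii) $O(\chi)$ words in total support finding all Maximal Exact Matches, counting, and locating within the same time, plus $O(\log n)$ per located occurrence.
\end{abstract}

\noindent\textbf{Keywords:} \textit{String attractor, Suffixient set, Maximal Exact Match, Text indexing, Repetitiveness measure}

\section{Introduction and Overview of the Paper}

In this paper, we study how little space suffices to store and search a repetitive text. Such space bounds are expressed through repetitiveness measures. The ones relevant here are the size $\gamma$ of a smallest string attractor, $b$ of a smallest bidirectional macro scheme, $z$ of the LZ77 parse, and $g$ of a smallest straight-line program, and the number $r$ of runs in the Burrows--Wheeler transform. A measure is \emph{reachable} if every text can be stored in a number of words proportional to it.

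Cenzato et al.~\cite{Suffixient} introduced the \emph{Suffixient Array}, a sample of $\chi$ text positions with $\gamma\le\chi$. Combined with a grammar, it finds all Maximal Exact Matches (MEMs) of a pattern of length $m$ in $O(m\log n)$ time and $O(\chi+g)$ words. The grammar can dominate this space: Fibonacci words have $\chi=O(1)$~\cite{FNRU}, while $g=\Omega(\log n)$ always holds. Cenzato et al.\ ask whether $\chi$ is reachable and whether random access is possible in $o(\chi\log(n/\chi))$ words. They also ask whether $O(\chi)$ words on top of a random access oracle suffice to count and locate all occurrences.

\paragraph{Reachability: state of the art}
Shibata and Bannai~\cite{SB} recently proved that $\chi$ is reachable, and in fact that $b=O(\chi)$. They note that the reachability of $\gamma$ remains open. Kempa and Prezza~\cite{KP}, who introduced attractors, showed that $\gamma=O(b)$ and that $O(\gamma\log(n/\gamma))$ words suffice. Kociumaka et al.~\cite{KNP} refined this bound using substring complexity, but their bound is still $\Omega(\gamma)$, and logarithmic when $\gamma$ is constant. Macro schemes cannot close the gap, since Thue--Morse words have $\gamma=O(1)$ and $b=\Theta(\log n)$~\cite{TM}. Indeed, $\gamma$ has been believed to be unreachable~\cite{NU}.

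\paragraph{Queries: state of the art}
The representation of~\cite{SB} comes with no query algorithms. The $r$-index~\cite{GNP} counts and locates in $O(r)$ words, and $\chi\le 2r$~\cite{FNRU}. Fujimaru et al.~\cite{FNRU} list random access in $O(\chi)$ words, and even in $O(r)$ words, as open. See also~\cite{DK} for the situation in $O(z)$ words.

\subsection{Our contributions}

\begin{enumerate}
\item \emph{The measure $\gamma$ is reachable.} Every text can be encoded in $O(\gamma\log n)$ bits, and this is optimal (Corollary~\ref{cor:reach}). In the same space we can read the text from any of $O(\gamma)$ preselected positions, in $O(\log\log n)$ amortized time per letter (Theorem~\ref{thm:book}).
\item \emph{Random access} takes $O(n^\varepsilon)$ time in $O(\gamma)$ words, for any constant $\varepsilon>0$. It takes $O(\log^2n)$ time in $O(\gamma+\gamma\log(n/\gamma)/\log\log n)$ words (Theorem~\ref{thm:access}).
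\item \emph{Pattern matching.} One occurrence can be found in $O(m\log n\log\log n)$ time within $O(\gamma)$ words. Within $O(b)\subseteq O(z)$ words, all occurrences can be located in $O(\log n)$ further time each (Theorem~\ref{thm:locate}).
\item \emph{A self-index of $O(\chi)$ words} finds all MEMs, counts, and locates within the time of item~3, with no oracle (Theorem~\ref{thm:chi}).
\end{enumerate}

Item~4 removes the term $g$ from the result of~\cite{Suffixient} at the price of a factor $\log\log n$ in time. Items~2 and~4 answer the two questions of Cenzato et al.\ on queries. Pattern matching times are expected, because the queries use hash tables, but the answers are always correct. We do not obtain polylogarithmic random access in $O(\gamma)$ words, and we make no claim on I/O complexity or on fast construction.

\paragraph{Tilings}
Section~\ref{sec:tiles} covers the text with $O(\log n)$ levels of overlapping \emph{tiles}. This is a variant of locally consistent parsing by the local minima of a random order, as used by Christiansen et al.~\cite{CEKNP}. Each level has $O(\gamma)$ distinct tiles in expectation. Storing the hierarchy as a grammar would cost a pointer per tile, whereas we can afford only $O(1)$ bits per tile.

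\paragraph{Reading the text with a permutation}
Section~\ref{sec:read} replaces all pointers by bitvectors and one permutation $\pi$. The permutation converts a rank by left context into a rank by right context, much as the LF mapping does~\cite{FM}.

\paragraph{The size of the permutation}
Section~\ref{sec:size} is the core of the paper. It shows that the points $(x,\pi(x))$ are so clustered that $\pi$ fits in $O(\gamma\log n)$ bits. Apart from a small remainder, each cluster is charged to an attractor position whose context becomes rarer from one level to the next. These charges telescope. Sections~\ref{sec:access} and~\ref{sec:match} derive the applications.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and take logarithms in base~2. A \emph{text} $T[1,n]$, $n\ge2$, is a string over a polynomial integer alphabet whose last letter occurs only once. We use the RAM with words of $\Theta(\log n)$ bits. Space bounds do not include the working memory of a query. $LCP$ and $LCS$ denote the lengths of the longest common prefix and suffix, and \emph{colex} order compares strings from right to left.

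\begin{definition}[String attractor \cite{KP}]
A set $\Gamma\subseteq[n]$ is an \emph{attractor} of $T$ if every nonempty substring has an occurrence containing a position of $\Gamma$. The minimum size of an attractor is $\gamma$.
\end{definition}

We often extend a text periodically in both directions. Since $n\in\Gamma$, the attractor property also holds for the substrings of the extension. We write $\occ(y)$ for the number of occurrences of $y$ that start in $[n]$; the empty string has $n$ occurrences.

\begin{definition}[The measure $\chi$ {\cite[Section 5]{Suffixient}}]
A string is \emph{right-special} if it is followed in $T$ by two different letters. A \emph{right extension} is a substring $\beta c$ where $\beta$ is right-special and $c$ is a letter. It is \emph{supermaximal} if it is not a proper suffix of another right extension. There are $\chi$ supermaximal extensions, and a Suffixient Array holds the end of one occurrence of each.
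\end{definition}

We use two textbook tools~\cite{Nav}. A bitvector of length $N$ supports rank and select in constant time within $O(N)$ bits. A set of $N$ grid points can be stored in $O(N)$ words so that the points in a rectangle are listed with $O(\log N)$ delay.

For a permutation $f$ of $[N]$, cut $[N]^2$ into aligned $\lambda\times\lambda$ \emph{cells}, and let $c_f(\lambda)$ be the number of cells containing some $(x,f(x))$. Define
\[
\cost(f)=\sum_{0\le j\le\log N}c_f(2^j).
\]
The terms of this sum are non-increasing, and the sum is essentially the size of a quadtree of $f$ (cf.~\cite{BLN}). The following variant supports evaluation.

\begin{lemma}\label{lem:perm}
A permutation $f$ can be stored in $O(\cost(f))$ bits and evaluated in $O(\log\log N)$ time.
\end{lemma}
\begin{proof}
Take $\lambda_0=1$, $\lambda_1=2$, and $\lambda_{i+1}=\lambda_i^2$ for $i\ge1$, until $N$ is reached. For each $i$, list the nonempty $\lambda_i$-cells by their first coordinate. A bitvector marks where each strip of $\lambda_i$ arguments begins in the list. A strip has between $1$ and $\lambda_i$ nonempty cells.

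Each $\lambda_i$-cell stores its offset inside the enclosing $\lambda_{i+1}$-cell, and the index of that cell within its strip. This takes $O(2^i)$ bits. Starting from the $x$-th cell of the first list, we visit all enclosing cells, whose strips are known from $x$, and add up the offsets to get $f(x)$.

For the space, $c_f(1)=N$ pays for $i\le1$. For $i\ge2$, the value $2^{i-2}c_f(\lambda_i)$ is at most the sum of $c_f(2^j)$ over $\lambda_{i-1}<2^j\le\lambda_i$.
\end{proof}

\section{Tilings}\label{sec:tiles}

In Sections~\ref{sec:tiles}--\ref{sec:size}, $S[1,n]$ is a periodically extended text with an attractor $\Gamma$ of size $\gamma$. An interval of positions also stands for the string it spells.

We construct sets of strings $V_0,\dots,V_K$. A \emph{$k$-tile} is any occurrence in $S$ of a string of $V_k$, and that string is its \emph{name}. No $k$-tile will contain another, so the $k$-tiles form a sequence. The \emph{span} of some consecutive tiles is their union. A \emph{run} is a maximal sequence of consecutive tiles with the same name.

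\begin{definition}[Tiling]
$V_0$ is the set of letters of $S$. If $|V_k|=1$, stop and set $K=k$. Otherwise, order $V_k$ uniformly at random, independently of the previous choices. A \emph{valley} is a sequence of consecutive $k$-tiles named $x\,v^t\,y$, with $t\ge1$ and $x>v<y$. The set $V_{k+1}$ consists of the strings that span from the first tile of a valley to the last tile of the next valley.
\end{definition}

\begin{lemma}\label{lem:tiles}
For every $k$:
\begin{enumerate}
\item no $k$-tile contains another, and every position lies in at least one and at most four $k$-tiles;
\item the names of two consecutive $k$-tiles determine the string they span.
\end{enumerate}
Moreover $K\le\log n$, and there is exactly one $K$-tile per period of $S$.
\end{lemma}
\begin{proof}
Both properties are clear for $k=0$. Assume them for $k<K$. Equal substrings contain the same sequence of $k$-tiles. Hence every occurrence of a string of $V_{k+1}$ spans two consecutive valleys. So the $(k+1)$-tiles cover $S$, none contains another, and two consecutive ones are glued along the last valley of the first. This also gives property~2.

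Fix a position, and consider the at most four $k$-tiles containing it. A valley that includes one of them has a minimum among these tiles and their two neighbours. Minima of different valleys are not adjacent, so there are at most three such valleys. Thus at most four $(k+1)$-tiles contain the position.

For the same reason, the number of tiles per period at least halves at each level. The $K$-tiles have equal names, are equally spaced, and cover $S$. Their spacing is therefore a period of $S$, so it is $n$.
\end{proof}

A \emph{$k$-edge} $uv$ is the string spanned by two consecutive $k$-tiles named $u$ and $v$. Its \emph{body} is what follows the prefix $u$. An edge contains exactly two $k$-tiles, so
\begin{equation}\label{eq:free}
\text{no $k$-edge is a prefix or a suffix of another.}
\end{equation}
The body of a $(k+1)$-edge consists of at least two bodies of $k$-edges. Hence bodies of $k$-edges have length at least $2^k$.

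An edge $uu$ is a \emph{loop}. If its body has length $\rho$, then $|u|\ge\rho$ and every run of $u$ spans a string with period $\rho$. If some run of $u$ has five or more tiles, then $|u|\le4\rho$ by Lemma~\ref{lem:tiles}.

\begin{definition}[Sites and windows]
A \emph{$k$-site} is a $k$-tile that is first or last in its run. For a position $x$, let $R_k^i(x)$ be the interval from $x+1$ to the end of the $i$-th $k$-tile that starts after $x$. Define $L_k^i(x)$ symmetrically to the left of $x$. For $k<K$, the \emph{window} of $x$ is
\[
W_k(x)=L^3_{k+1}(x)\cup\{x\}\cup R^3_{k+1}(x),
\]
and $w_k(x)$ is the number of $k$-sites it contains. Put $M_k=\sum_{q\in\Gamma}w_k(q)^2$ and $M=\sum_{k<K}M_k$.
\end{definition}

All these intervals have length $O(n)$. A $(k+1)$-tile begins and ends with a $k$-site and contains at least five $k$-tiles. In particular $R_k^3(x)\subseteq R_{k+1}^1(x)$, and the windows of $x$ are nested. Since a $(k+1)$-edge contains only two $(k+1)$-tiles,
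\begin{equation}\label{eq:window}
\text{if a substring of a $(k+1)$-edge occurs across $x$, that occurrence lies in $W_k(x)$.}
\end{equation}

\begin{lemma}\label{lem:random}
We have $\E M=O(\gamma\log n)$. With probability at least $3/4$, all positions $x$ satisfy $\sum_kw_k(x)=O(\log n)$.
\end{lemma}
\begin{proof}
Condition on $V_0,\dots,V_k$, and consider the first $t$ runs among the $k$-tiles that start after $x$. If they contain four valleys, then they contain the end of $W_k(x)$. Otherwise their names split into at most eight strictly monotone sequences, one of which has length at least $t/8$. This has probability at most $2t/\lceil t/8\rceil!$.

The same holds on the left. A run has at most two sites, and at most four tiles contain $x$. So the conditional expectation of $2^{w_k(x)}$ is bounded by a constant. This proves the first claim, and gives $\E\,2^{\sum_kw_k(x)}=n^{O(1)}$. The second claim follows from Markov's inequality and a union bound over $x\in[n]$.
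\end{proof}

\begin{lemma}\label{lem:exp}
The sum of $\log t$, over all distinct triples $(k,u,t)$ such that $t\ge5$ and some run of $k$-tiles is named $u^t$, is $O(\gamma\log n)$.
\end{lemma}
\begin{proof}
Let $\rho$ be the body length of the loop $uu$. Extend the span of the run to a maximal interval $I$ with period $\rho$. The tiles inside $I$ are exactly those of the run. Indeed, if the next tile were inside $I$, shifting it back by $\rho$ would give a tile strictly between it and the second last tile of the run. That can only be the last tile of the run, so the next tile would be named $u$. The left side is symmetric.

Add one letter on each side of $I$, and pass to an occurrence of this string that contains some $q\in\Gamma$. There the tiles inside $I$ again form a whole run $u^t$. At least $(t-4)/2\ge t/10$ of them lie on one side of $q$, say after it.

The first of these starts within distance $\rho$ of $q$, so $|R_k^1(q)|\le\rho+|u|\le5\rho$. All tiles that start after $q$, up to the end of the run, are named $u$. So $R_{k+1}^1(q)$ reaches beyond the run and has length at least $\rho t/10$. Therefore
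\[
\log t\le\log|R^1_{k+1}(q)|-\log|R^1_k(q)|+\log50 .
\]
The run is determined by $q$, $k$, and the side. For each $q$ and side, the sum over $k$ telescopes to $O(\log n)$.
\end{proof}

\section{Reading the Text with a Permutation}\label{sec:read}

We spell the body of a $(k+1)$-edge by walking from one $k$-site to the next.

\begin{definition}[States and points]
A \emph{state} of level $k$ consists of a $(k+1)$-edge $E$ and a $k$-site inside $E$. The site ranges from the last $k$-tile of the first $(k+1)$-tile of $E$ (the \emph{initial} state) to the last $k$-tile of $E$ (the \emph{final} state). The \emph{row} of a state is the prefix of $E$ that ends with the site. Its \emph{in-edge} is the $k$-edge that ends the row.

A \emph{point} is a state that is not final. Its \emph{class} is $(k,u)$, where $u$ is the name of its site. Its \emph{column} is the string spanned by the tiles $u^tv$, $v\ne u$, from the site to the first tile of the next run. The point is a \emph{move} if $t=1$, and a \emph{repeat} otherwise.
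\end{definition}

The initial and the final site are both first in their runs, so all these notions depend only on the string $E$. From a move, the next state is reached along the edge $uv$. From a repeat, whose site is first in its run, it is reached along $t-1$ copies of the loop $uu$.

The row of a point contains exactly one $(k+1)$-tile, as a prefix. So, among the points of a level, no row is a proper suffix of another. By~\eqref{eq:free}, no column is a proper prefix of another.

The \emph{kind} of a move is its edge $uv$. The kind of a repeat consists of $u$, $t$, and the bit telling whether the edge $uv$ is lexicographically smaller than the loop $uu$. By~\eqref{eq:free}, each kind is a lexicographic interval of the columns of its class. We use three orders, each of which sorts by level first:
\begin{itemize}
\item[$\oA$:] states by the colex order of rows, then by the lexicographic order of $E$;
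\item[$\oB$:] points by the colex order of $u$, then by kind (in the order of the columns), then by $\oA$;
\item[$\oC$:] points by the colex order of $u$, then by the lexicographic order of columns, then by $\oA$.
\end{itemize}
Let $N$ be the number of points. Ranks of points are taken among the points only, so each class occupies the same interval of $[N]$ in all three orders. Let $\pi$ map the $\oA$-rank of a point to its $\oB$-rank. Order $\oC$ is only used in the analysis.

\begin{lemma}\label{lem:read}
There is a structure of $O(\gamma\log n+\cost(\pi))$ bits with the following property. Given a position $x$ whose letter occurs once in $S[1,n]$, it outputs $S[x+1],S[x+2],\dots$, and the first $\ell$ letters take $O((\ell+\log n)\log\log N)$ time.
\end{lemma}
\begin{proof}
The \emph{out-order} sorts edges by level, by the colex order of their first name, and then lexicographically. The \emph{in-order} sorts them by level and then in colex order. To \emph{traverse} an edge means: given its out-rank, output its body and return its in-rank. There are at most $2\gamma$ edges of level $0$, and we traverse them with a table.

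\emph{Traversing a $(k+1)$-edge.} In order $\oA$, the initial states appear in the out-order of their edges, and the final states in the in-order. We mark both by bitvectors. It remains to get from a point to the next state. We first apply $\pi$. Bitvectors along $\oB$ mark the repeats, the first repeat of each class, and the first point of each kind. Another bitvector marks the loops in the out-order. Every edge of level below $K$ is used by some point, so these bitvectors give the out-rank of the edge to follow.

Suppose the point is a move along $e$. We traverse $e$ recursively and get its in-rank. In order $\oA$, the non-initial states form one block per in-edge, and the blocks follow the in-order. We mark their starts. The block of $e$ consists of the successors of the moves along $e$. They keep their relative order, because all their rows are extended by the same body. So the offset of the point within its kind is the offset of the next state within the block.

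Suppose the point is a repeat. We store $t$ in $O(\log t)$ bits for each kind, with a bitvector of delimiters. By Lemma~\ref{lem:exp} this takes $O(N+\gamma\log n)$ bits. We traverse the loop $t-1$ times. The successors of repeats are the states whose in-edge is a loop, and we mark them. We store the permutation $\pi'$ from the repeats, in order $\oB$, to their successors, in order $\oA$.

We claim that $\cost(\pi')=O(N)$. Each class occupies the same interval on both sides of $\pi'$. Split its repeats into four groups, according to the bit in their kind and to whether their in-edge $xu$ is colex smaller than $uu$. Within a group, $\oB$ is monotone in $t$, and $\pi'$ preserves the order among equal values of $t$. For $t<t'$, the two new rows compare as the in-edge of the shorter repeat compares with $uu$. So $\pi'$ either preserves or reverses the order of the blocks of equal $t$. The polygonal path through the pairs $(x,\pi'(x))$ of a group therefore has length linear in the number of repeats of the class. Joining all these paths gives one of length $O(N)$, which meets $O(1+N/\lambda)$ cells of side $\lambda$. The claim follows.

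We store $\pi$ and $\pi'$ by Lemma~\ref{lem:perm}. Since $N\le\cost(\pi)$, the space is as stated.

\emph{Starting at $x$.} Let $E_k$ be the $k$-edge whose body covers $x$. It occurs once per period. We store the in-rank of $E_0$; there are at most $\gamma$ choices of $x$, as they all lie in $\Gamma$. For $k<K$, the edge $E_k$ is not a loop, since a loop would repeat $S[x]$ at distance less than $n$. Hence $E_k$ is the in-edge of exactly one non-initial state, which we find from the in-rank of $E_k$. From that state we finish the traversal of $E_{k+1}$, obtain its in-rank, and continue upwards. After $E_K$ we traverse $E_K$ again.

\emph{Time.} Each step from a point to the next state costs $O(\log\log N)$ and starts at least one traversal. While $\ell$ letters are output, at most $\ell/2^k$ traversals of level $k$ run from start to end. Each level also has at most one ascent and one unfinished traversal.
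\end{proof}

\section{The Size of the Permutation}\label{sec:size}

We measure how common a string $y$ is at level $k$ by
\[
\mu_k(y)=\sum_{q\in\Gamma:\ y\text{ occurs in }W_k(q)}w_k(q),
\qquad
h_k(y)=\log\frac{|y|}{\mu_k(y)} .
\]
Extending $y$ can only decrease $\mu_k(y)$ and increase $h_k(y)$. By~\eqref{eq:window}, we can fix for each $(k+1)$-edge an occurrence inside some $W_k(q)$, $q\in\Gamma$. This maps the points of level $k$ injectively to pairs formed by $q$ and a site of $W_k(q)$. Hence $N\le M$, and
\begin{equation}\label{eq:mu}
\text{at most $\mu_k(y)$ points of level $k$ have $y$ as a substring of their edge $E$.}
\end{equation}

We will charge $\cost(\pi)$ to the sums
\[
X^R=\sum_{k<K}\sum_{q\in\Gamma}\Bigl(h_k(R^3_{k+1}(q))-h_k(R^1_k(q))\Bigr),
\qquad
X^0=\sum_{k<K}\sum_{q\in\Gamma}\ \sum_{k\text{-tiles }s\ni q}\log\frac{\occ(s)}{\occ(W_k(q))},
\]
and to the mirror image $X^L$ of $X^R$.

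\subsection{Charging cells to the attractor}

\begin{lemma}\label{lem:cells}
$\cost(\pi)=O(M+X^R+X^L+X^0)$.
\end{lemma}
\begin{proof}
Let $\theta$ map $\oA$-ranks to $\oC$-ranks. We first check that $c_\pi(\lambda)=O(c_\theta(\lambda))$. Each kind occupies the same interval in $\oB$ and $\oC$. Split the points in a cell of $\theta$ into three sets: those of the first kind meeting the cell's $\oC$-interval, those of the last kind, and the rest. The third set stays in that interval under $\oB$. Each of the other two lies within $\lambda$ consecutive $\oB$-ranks, since $\oB$ sorts a kind by $\oA$.

It thus suffices to bound $\sum_{j\ge1}c_\theta(2^{4j})$ over $2^{4j}\le N$. Fix $j\ge1$, and put $\lambda=2^j$ and $D=\lambda^3$. A \emph{square} is a set of points lying within $D$ consecutive ranks in both $\oA$ and $\oC$. A square meets at most four cells of side $\lambda^4$.

\medskip\noindent\emph{Step 1: left and right words.}
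Points in classes of size at most $\lambda^4$ lie within distance $\lambda^4$ of the diagonal, so they meet $O(N/\lambda^4)$ cells. Discard them, and consider a larger class $(k,u)$.

The \emph{left word} $\alpha$ of a point is the shortest suffix of its row that ends the rows of at most $D$ points of the class. If there is no such suffix, $\alpha$ is the whole row. The \emph{right word} $\beta$ is defined in the same way from the prefixes of the column. Both properly extend $u$. Within the class, no left word is a proper suffix of another, and no right word is a proper prefix of another. We also have:
\begin{itemize}
\item[$(*)$] Points with the same right word that lie within $D$ consecutive $\oA$-ranks form a square. So do points with the same left word that lie within $D$ consecutive $\oC$-ranks.
\end{itemize}
For the first statement, either the right word selects an interval of at most $D$ ranks of $\oC$, or the points share their column, and $\oC$ sorts a column by $\oA$. The second is symmetric, since $\oA$ and $\oC$ agree on points that share their row.

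We discard two more sets of points. First, points with the same row and the same column are consecutive, and in the same order, in $\oA$ and $\oC$. We discard such groups when they have more than $D$ points. They meet $O(N/D)$ cells in total.

Second, suppose the loop $uu$ exists and has body length $\rho$. We discard the points whose left or right word has period $\rho$. Strings with period $\rho$ that end with $u$ are suffixes of one another, so at most one left word has this period. By~\eqref{eq:free} no whole row has it, so this word belongs to at most $D$ points. The same holds for right words. We lose at most $2D$ points per class, and at most $2N/\lambda$ in total.

The \emph{type} of a remaining point is $(\alpha,\beta)$. By $(*)$ and the first of these two discards, the remaining points of each type form a square.

\medskip\noindent\emph{Step 2: witnesses.}
Take a remaining point with column $u^tv$. The second discard and~\eqref{eq:free} give the following facts for any $k$-tile $s$ named $u$.
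\begin{itemize}
\item[(a)] If $\beta$ occurs starting with $s$, then $s$ is the $t$-th last tile of its run. The occurrence ends after that run, and no later than the tile following the run.
\item[(b)] If $\alpha$ occurs ending with $s$, then the occurrence starts before the run of $s$. If moreover the point is a repeat, then $s$ is first in its run.
\end{itemize}
For (a), note that $\beta$ contains $t$ tiles $u$ and ends with a prefix of the edge $uv$ that is not a prefix of $uu$. For the last claim of (b), note that otherwise $\alpha$ would be a common suffix of the in-edge $xu$, $x\neq u$, and of $uu$. It would then have period $\rho$.

Write $\alpha\bowtie\beta$ for $\alpha$ and $\beta$ glued along $u$. This is a substring of a $(k+1)$-edge. For each type, fix an occurrence of $\alpha\bowtie\beta$ that contains some $q\in\Gamma$, and let $s$ be the tile at which the two words are glued. We call $(q,s)$ the \emph{witness} of the type. The occurrence lies in $W_k(q)$ by~\eqref{eq:window}, and $s$ is a site by (a) and (b). At most one type can occur at any given tile, so different types of a level have different witnesses.

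\medskip\noindent\emph{Step 3: cheap and expensive types.}
In each of three cases we call some types \emph{cheap}, and cover their points by $O(M/\lambda)$ squares over all levels. Every other type is \emph{expensive} and gets its own square. We count expensive types over all $j$ at once.

\emph{Case 1: $q$ lies in $s$.} The type is cheap if $\occ(\alpha\bowtie\beta)\ge\occ(u)/\lambda$. Different types occur at different tiles, so a class has at most $\lambda$ cheap types. This makes at most $N/\lambda^3$ in total. For an expensive type, $j<\log(\occ(s)/\occ(W_k(q)))$. So there are at most $X^0$ expensive types over all $j$.

\emph{Case 2: $q$ lies before $s$.} Let $\alpha'$ be the part of $\alpha$ after $q$, and let $y=\alpha'\bowtie\beta$. The type is cheap if $h_k(y)-h_k(\alpha')\le j$, which implies
\begin{equation}\label{eq:cheap}
\mu_k(\alpha')\le\lambda\,\mu_k(y)\qquad\text{and}\qquad|y|\le\lambda|\alpha'| .
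\end{equation}
Consider the pairs $(\alpha',\beta)$ that arise from cheap types. For each $\beta$, \emph{keep} the pairs whose $\alpha'$ is minimal in the suffix order. Every point of a cheap type has, for some kept pair, right word $\beta$ and a row ending with $\alpha'$.

The points whose row ends with $\alpha'$ form an interval of $\oA$. Its length exceeds $D$, because $\alpha'$ is a proper suffix of a left word, and it is at most $\mu_k(\alpha')$ by~\eqref{eq:mu}. Cut it into pieces of length at most $D$. By $(*)$ and~\eqref{eq:cheap}, a kept pair needs at most $2\lambda\mu_k(y)/D$ squares.

We claim that the strings $y$ of only $O(\lambda w_k(q'))$ kept pairs occur in a window $W_k(q')$. At most one kept pair occurs glued at any given tile, so consider a tile that is not a site. By (a), the pair comes from a repeat, whose in-edge $xu$ is not the loop. As the tile is preceded by a tile $u$, the string $\alpha'$ is a common suffix of $xu$ and $uu$. Hence $|\alpha'|\le|u|+\rho$, which is at most $5\rho$ unless the run has fewer than five tiles. By (a), $y$ reaches beyond the end of the run. By~\eqref{eq:cheap}, the tile is thus among the last $5\lambda$ of a run whose last tile is a site in the window. This proves the claim.

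Consequently, $\sum\mu_k(y)=O(\lambda M_k)$ over the kept pairs of level $k$. They need $O(\lambda^2M_k/D)=O(M_k/\lambda)$ squares.

For the expensive types, let $s_1,\dots,s_e$ be the $k$-sites inside $R^3_{k+1}(q)$. Let $y_i$ be the prefix of $R^3_{k+1}(q)$ that ends with $s_i$. If $s=s_i$, then $\alpha'=y_i$, and by (a) $y$ is a prefix of $y_{\min(i+2,e)}$. So $(q,s_i)$ witnesses an expensive type only when
\[
j<h_k(y_{\min(i+2,e)})-h_k(y_i).
\]
These differences add up to at most $2(h_k(y_e)-h_k(y_1))$. Since $y_e=R^3_{k+1}(q)$ and $y_1\supseteq R_k^1(q)$, there are at most $2X^R$ expensive types over all $j$.

\emph{Case 3: $q$ lies after $s$.} Let $\beta'$ be the part of $\beta$ before $q$, and let $y=\alpha\bowtie\beta'$. The type is cheap if $h_k(y)-h_k(\beta')\le j$. For each $\alpha$, keep the cheap pairs $(\alpha,\beta')$ whose $\beta'$ is minimal in the prefix order. Cutting intervals of $\oC$, we again need at most $2\lambda\mu_k(y)/D$ squares per kept pair.

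Suppose a kept pair occurs at a tile that is not a site. By (b) it comes from a move, so $\beta'$ is a common prefix of a non-loop edge $uv$ and of $uu$. Also by (b), $y$ starts before the run. As in Case~2, the tile is among the first $5\lambda$ of its run, and the cheap types need $O(M_k/\lambda)$ squares.

For an expensive type, (a) shows that $s$ is one of the last two $k$-sites that end before $q$. Moreover $L_k^1(q)\subseteq\beta'\subseteq y\subseteq L_{k+1}^3(q)$. So there are at most $2X^L$ expensive types over all $j$.

\medskip
Altogether, $c_\theta(2^{4j})$ is $O(M/2^j)$ plus four times the number of expensive types for this $j$. Summing over $j$ proves the lemma.
\end{proof}

\subsection{The charges telescope}

The sum $X^R$ does not telescope as it stands, because $\mu_k$ changes with $k$. We bound the effect of this change with the covering argument behind the weak-type maximal inequality of Hardy and Littlewood.

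\begin{lemma}\label{lem:side}
$X^R$ and $X^L$ are $O(M+\gamma\log n)$.
\end{lemma}
\begin{proof}
By symmetry we only treat $X^R$. Since $R^3_{k+1}(q)\subseteq R^1_{k+2}(q)$, the lengths in the definition of $h_k$ contribute $O(\log n)$ for each $q$. It remains to bound $\sum_kY_k$, where
\[
Y_k=\sum_{q\in\Gamma}\Bigl(\log\mu_k(R^1_k(q))-\log\mu_k(R^3_{k+1}(q))\Bigr).
\]
For $i\in\{1,3\}$, let $\varphi_k^i(q)$ be the number of $q'\in\Gamma$ such that the string $R_k^i(q)$ is a suffix of $R_k^i(q')$. Put $\Phi_k^i=\sum_q\log\varphi_k^i(q)$, so that $0\le\Phi_k^i\le\gamma\log\gamma$. We claim that, for $k<K$,
\begin{equation}\label{eq:phi}
\Phi^i_{k+1}\le\sum_q\log\mu_k(R^i_{k+1}(q)),
\qquad
\sum_q\log\mu_k(R^i_k(q))\le\Phi^i_k+8M_k .
\end{equation}
The first inequality holds term by term, as $R^i_{k+1}(q')\subseteq W_k(q')$.

For the second, let $Q_e$ be the set of $q$ with $\mu_k(R_k^i(q))\ge2^e\varphi_k^i(q)$. Let $Z$ consist of the suffix-minimal strings among the $R_k^i(q)$ with $q\in Q_e$. Every member of $Q_e$ is counted by the value $\varphi_k^i$ of some string in $Z$. Hence $|Q_e|\le2^{-e}\sum_{y\in Z}\mu_k(y)$.

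A string of $Z$ contains exactly $i$ tiles of level $k$ and ends with one. So each of its occurrences is a suffix of the span of $i+1$ consecutive tiles, and different strings of $Z$ require different spanned strings. The tiles of one run end at most $i+1\le4$ different such strings. Every run with a tile in $W_k(q')$ has a site there. Thus $W_k(q')$ contains at most $4w_k(q')$ strings of $Z$, and $|Q_e|\le4M_k/2^e$. Summing over $e\ge0$ proves~\eqref{eq:phi}.

From~\eqref{eq:phi} we get $Y_k\le\Phi^1_k-\Phi^3_{k+1}+8M_k$. Since $R_k^3(q)\subseteq R^1_{k+1}(q)$, we also get $\Phi^1_{k+1}\le\Phi_k^3+8M_k$. Setting $\Phi^1_{K+1}=M_K=0$, we conclude that
\[
Y_k\le\Phi_k^1-\Phi^1_{k+2}+8M_k+8M_{k+1}.
\]
Therefore $\sum_kY_k\le2\gamma\log\gamma+16M$.
\end{proof}

\begin{lemma}\label{lem:inside}
$\E X^0=O(\gamma\log n)$.
\end{lemma}
\begin{proof}
Fix $q$, write $W_i=W_i(q)$, and let $W_{-1}$ be empty. The numbers $\delta_i=\log(\occ(W_{i-1})/\occ(W_i))$ are nonnegative and add up to at most $\log n$. For a $k$-tile $s\ni q$,
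\[
\log\frac{\occ(s)}{\occ(W_k)}\le\sum_{0\le i\le k:\ W_i\not\subseteq s}\delta_i .
\]
Condition on $V_0,\dots,V_{i+1}$, which determine $W_i$ and $\delta_i$. It suffices to show that $\delta_i$ appears for $O(1)$ pairs $(k,s)$ in expectation.

At most four pairs have $k=i$. If $k>i$, then $s$ has an endpoint in $W_i$. Only $O(1)$ endpoints of $(i+1)$-tiles lie in $W_i$. A right endpoint at one level is always a right endpoint at the level below, of a tile whose predecessor has a smaller name. So a right endpoint survives each further level with conditional probability at most $1/2$. The same holds for left endpoints, and the expectation is bounded by a geometric series.
\end{proof}

Combining Lemmas~\ref{lem:random} and~\ref{lem:cells}--\ref{lem:inside} with Markov's inequality, we obtain:

\begin{corollary}\label{cor:good}
$\E\,\cost(\pi)=O(\gamma\log n)$. With probability at least $1/2$, the structure of Lemma~\ref{lem:read} takes $O(\gamma)$ words and every position $x$ satisfies $\sum_kw_k(x)=O(\log n)$.
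\end{corollary}

\section{Bookmarks and Random Access}\label{sec:access}

\subsection{Reading from bookmarks}

Following Gagie et al.~\cite{GGKNP}, we call \emph{bookmarks} the positions, fixed at construction time, from which the text can be read.

\begin{theorem}\label{thm:book}
Let $T[1,n]$ be a text with an attractor of size $\gamma$, and let $B\subseteq[n]$. There is a structure of $O(\gamma+|B|)$ words that supports the following.
\begin{enumerate}
\item Given $p\in B$ and $\ell$, output $T[p,p+\ell-1]$ in $O((\ell+\log n)\log\log n)$ time.
\item Given $P[1,m]$, answer on-line any $d$ queries $LCP(P[i,m],T[p,n])$ or $LCS(P[1,i],T[1,p])$ with $p\in B$, in $O((m+d\log n)\log\log n)$ total expected time.
\end{enumerate}
\end{theorem}
\begin{proof}
Add $1$ to $B$. Let $S$ be the concatenation of the strings $\#_pT[p,n]$ over $p\in B$, followed by a new terminator. Here the $\#_p$ are distinct new letters. Then $|S|=O(n^2)$. The new letters, together with the attractor inside the copy of $T[1,n]$, form an attractor of $S$. Apply Lemma~\ref{lem:read} to a tiling of $S$ that satisfies Corollary~\ref{cor:good}. Reading from $\#_p$ gives part~1.

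For part~2 we treat $LCP$; a second structure on the reversed text handles $LCS$. Preprocess $P$ in $O(m)$ expected time for constant-time $LCP$ queries between its suffixes. To answer a query, read from $\#_p$ and compare with $P$.

A hash table, shared by all $d$ queries, records each edge whose body has been traversed and matched in full. The key is its out-rank. The value is its in-rank and an occurrence of its body in $P$. When we meet a recorded edge, one $LCP$ query inside $P$ either skips it or ends the query. In a repeat, once the first copy of the loop has matched, one $LCP$ query inside $P$ handles all the other copies. Each step from a point to the next state thus takes $O(\log\log n)$ expected time.

It remains to count steps. Consider the edge occurrences that contain $\#_p$ or the position where the query stops. By~\eqref{eq:window} and Corollary~\ref{cor:good}, they account for $O(\log n)$ steps per query. Every other $(k+1)$-edge that we enter is a substring of $P$, and is never entered again. Choose an occurrence in $P$ for each of these edges. They span different pairs of consecutive occurrences in $P$ of strings of $V_{k+1}$, so their bodies are disjoint. A step of level $k$ covers at least $2^k$ letters. Hence these edges have at most $\sum_km/2^k\le2m$ steps in total.
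\end{proof}

\begin{corollary}\label{cor:reach}
Every text can be encoded in $O(\gamma\log n)$ bits. Conversely, for $1\le t\le n/2$, encoding the texts of length $n$ with $\gamma\le\chi\le t+2$ requires $\Omega(t\log n)$ bits in the worst case.
\end{corollary}
\begin{proof}
For the upper bound, take $B=\{1\}$. For the lower bound, replace $t$ zeros of $0^{n-1}\$$ by the letters $1,\dots,t$. This gives at least $(n/2)^t$ texts. Their right-special strings consist of zeros only, so each letter ends exactly one supermaximal extension.
\end{proof}

The encoder never uses the attractor, which only appears in the analysis. So a randomized polynomial-time algorithm produces an encoding of expected size $O(\gamma\log n)$ bits, although computing $\gamma$ is NP-hard~\cite{KP}.

\subsection{Random access}

Kempa and Prezza~\cite{KP} access a position by repeatedly moving it closer to the attractor. With Theorem~\ref{thm:book}, a stage that reduces the distance by any factor $\tau$ fits in $O(\gamma)$ words. The parse used below is a variant of the synchronizing sets of Kempa and Kociumaka~\cite{KK}.

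\begin{theorem}\label{thm:access}
Let $\tau\ge2$ be an integer and $H=\max(1,\lceil\log_\tau(n/\gamma)\rceil)$. There is a structure of $O(H\gamma)$ words that returns any $T[x]$ in $O(H(\tau+\log n)\log\log n)$ time.
\end{theorem}
\begin{proof}
Add to $\Gamma$ the position $1$ and $O(\gamma)$ equally spaced positions, so that every position is within distance $2\tau^H$ of $\Gamma$. We build one stage for each $\rho=\tau^{H-1},\dots,\tau$. It replaces a position within distance $2\tau\rho$ of $\Gamma$ by one within distance $2\rho$ that holds the same letter. After the last stage, we read the letter from one of the bookmarks $\max(1,q-2\tau)$, $q\in\Gamma$.

\emph{The parse.} In the periodic extension of $T$, let $F_i=T[i,i+2\rho-1]$. Call $i$ \emph{periodic} if $F_i$ has a period at most $\rho/2$. Order the distinct strings $F_i$ at random. Position $i$ is a \emph{cut} if
\begin{enumerate}
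\item exactly one of $i-1$ and $i$ is periodic, or
\item no position in $[i,i+\rho]$ is periodic, and the least of $F_i,\dots,F_{i+\rho}$ is $F_i$ or $F_{i+\rho}$.
\end{enumerate}
This depends only on $T[i-1,i+3\rho-1]$. We split $T$ into \emph{phrases} that start at position $1$ and at the cuts.

Suppose $i<i'\le i+\rho$ are periodic. By the periodicity lemma, $F_i$ and $F_{i'}$ have the same shortest period, and so does their union. Hence all positions between them are periodic, and an interval of length $\rho$ has $O(1)$ cuts of the first sort. Among $\rho+1$ consecutive non-periodic positions, each string $F_i$ appears at most twice. So a position is a cut of the second sort with probability at most $4/\rho$. Altogether, an interval of length $\rho$ meets $O(1)$ phrases in expectation.

The positions of a phrase are either all periodic or all non-periodic. In the first case the phrase has a period at most $\rho/2$. In the second case its length is at most $2\rho+1$. Otherwise, let $F_i$ be least among the $2\rho+1$ positions after its start; then $i$ or $i-\rho$ would be a cut inside the phrase. In both cases the shortest period $p$ of the phrase is at most $2\rho+1$.

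\emph{The stage.} Let $U$ be the sequence of phrases, each distinct phrase being one letter. The phrases that meet some interval $[q-3\rho,q+1]$, $q\in\Gamma$, form an attractor of $U$. To see this, take a sequence of phrases $T[a,e]$ that avoids them. The string $T[a-1,e+3\rho]$ has an occurrence containing some $q\in\Gamma$. There, the copy of $T[a,e]$ is parsed into the same phrases and meets $[q-3\rho,q+1]$.

For each $q$, consider the phrases that meet $[q-2\tau\rho,q+2\tau\rho]$, and bookmark the first and then every $\tau$-th of them. The attractor of $U$ and the bookmarks have expected size $O(\gamma)$. Fix an order attaining this, and apply Theorem~\ref{thm:book} to $U$. Store the text positions of the bookmarks. For each of the $O(\gamma)$ distinct phrases, store its length, its shortest period $p$, and an occurrence across $\Gamma$ of its prefix of length $p$.

Given a position, we find the preceding bookmark by binary search, and read at most $\tau$ letters of $U$ to reach the phrase containing the position. We reduce the offset modulo $p$ and move to the stored occurrence, which is within distance $2\rho$ of $\Gamma$.
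\end{proof}

Taking $\tau=\lceil n^{\varepsilon/2}\rceil$ gives $O(\gamma)$ words and $O(n^\varepsilon)$ time. Taking $\tau=\Theta(\log n)$ gives $O(\gamma+\gamma\log(n/\gamma)/\log\log n)$ words and $O(\log^2n)$ time.

\section{String Matching without an Oracle}\label{sec:match}

We use z-fast tries, with fingerprints chosen to be collision-free on the substrings of $T$ as in~\cite[Section 4.3]{Suffixient}. They do not access the text.

\begin{lemma}[z-fast tries \cite{BBPV,BBV}]\label{lem:zfast}
A set $Z$ of substrings of $T$ can be stored in $O(|Z|)$ words so that, after $O(m)$-time preprocessing of $P[1,m]$, the following are returned in $O(\log m)$ time for any substring $\beta$ of $P$:
\begin{enumerate}
\item the lexicographic range of the strings of $Z$ with prefix $\beta$, provided that it is nonempty;
\item a string of $Z$ that maximizes the $LCP$ with $\beta$, provided that $\beta$ occurs in $T$.
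\end{enumerate}
If the proviso fails, the answer is arbitrary. The symmetric statement holds for suffixes.
\end{lemma}

\subsection{Locating occurrences}

The next result uses the method of primary and secondary occurrences of K\"arkk\"ainen and Ukkonen~\cite{KU}, with Theorem~\ref{thm:book} providing the verification. Recall that a \emph{bidirectional macro scheme} partitions $T$ into phrases. Each phrase is either an explicit letter or a copy of another interval, its \emph{source}. Following the copies from any position must lead to an explicit letter.

\begin{theorem}\label{thm:locate}
There is a structure of $O(\gamma)$ words that finds an occurrence of $P[1,m]$, or reports that there is none, in $O(m\log n\log\log n)$ expected time. There is a structure of $O(b)$ words that lists all occurrences in $O(m\log n\log\log n+\occ(P)\log n)$ expected time.
\end{theorem}
\begin{proof}
For each $q\in\Gamma$, store the grid point given by the colex rank of $T[1,q]$ and the lexicographic rank of $T[q+1,n]$. Bookmark $q$ and $q+1$. For each $i\in[m]$, get the ranges of $P[1,i]$ and $P[i+1,m]$ from Lemma~\ref{lem:zfast}. Take one point in the resulting rectangle, if any, and verify it with one $LCS$ and one $LCP$ query. If $P$ occurs, then for some $i$ both ranges are correct and the rectangle is nonempty, and each of its points is an occurrence.

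For the second structure, let $\Gamma$ be the set of phrase ends of a smallest macro scheme. An occurrence that avoids $\Gamma$ lies inside a copied phrase, so it is a copy of another occurrence. Following the copies leads to an occurrence across $\Gamma$. In particular, $\Gamma$ is an attractor.

In the grid and in the verification, replace $T[1,q]$ by the phrase ending at $q$. If a point passes verification, both ranges are correct and we report the whole rectangle. This reports each occurrence across $\Gamma$ once, at its leftmost phrase end. For every reported occurrence, a second grid lists the sources containing it, and we recursively report the corresponding copies that avoid $\Gamma$. A copy that meets $\Gamma$ is met at most once in this way, and is skipped.
\end{proof}

\subsection{Counting occurrences}

To count, we use second differences of $\occ$ and the extension graphs familiar from the study of bispecial factors~\cite{Cas}. We work in the periodic extension of $T$. For substrings $\beta c$, $a\beta$, and $a\beta c$, where $a$ and $c$ are letters, define
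\begin{gather*}
f^+(\beta c)=\occ(\beta)-\occ(\beta c),\qquad f^-(a\beta)=\occ(\beta)-\occ(a\beta),\\
\Delta(a\beta c)=f^+(\beta c)-f^+(a\beta c)=f^-(a\beta)-f^-(a\beta c).
\end{gather*}
Thus $\Delta(a\beta c)\ge0$ counts the occurrences of $\beta$ that are neither preceded by $a$ nor followed by $c$. Call $y$ \emph{exceptional} if $\Delta(y)$, $f^+(y)$, and $f^-(y)$ are all positive.

\begin{lemma}\label{lem:exc}
There are at most $8\chi$ exceptional strings.
\end{lemma}
\begin{proof}
The substrings with $f^+>0$ are the right extensions. They form a forest with $\chi$ leaves, in which the parent is obtained by deleting the first letter. Symmetrically, the substrings with $f^->0$ form a forest. It has at most $2\chi$ leaves, because reversing a text at most doubles $\chi$~\cite{FNRU}. In any forest, the nodes with a sibling number at most twice the leaves. So at most $6\chi$ exceptional strings have a sibling in one of the two forests.

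Let $a\beta c$ be exceptional with no sibling in either forest. Consider the bipartite graph with an edge $(a',c')$ for each substring $a'\beta c'$. Both $a$ and $c$ have degree at least two, and all their other neighbours have degree one. Hence their component determines $a\beta c$, and all its edges touch $a$ or $c$. Since $\Delta(a\beta c)>0$, the graph has another component.

Now take the tree of right-special strings under deletion of the first letter, and attach each supermaximal $\beta c'$ to $\beta$. This tree has $\chi$ leaves. Each component of the graph of $\beta$ gives a different child of $\beta$. If it has a left vertex $a'$ of degree at least two, the child is $a'\beta$. Otherwise it is a star centred at some $c'$, and the child is $\beta c'$. So the remaining exceptional strings map injectively to nodes with a sibling, of which there are at most $2\chi$.
\end{proof}

\begin{lemma}\label{lem:count}
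There is a structure of $O(\chi)$ words that computes $\occ(P)$ in $O(m\log n\log\log n)$ expected time.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:locate} we may assume that $P$ occurs in $T$. We store the frequencies of the at most $\chi$ letters. For $i<j$, write $\Delta_{i,j}=\Delta(P[i,j])$. Telescoping twice gives
\[
\occ(P)=n-\sum_jf^+(P[1,j])=n-\sum_jf^+(P[j])+\sum_{i<j}\Delta_{i,j}.
\]

For each $j$, let $i_j$ be the largest $i$ with $f^+(P[i,j])=0$, if there is one. Then $\Delta_{i,j}=0$ for $i<i_j$, and $\sum_i\Delta_{i,j}=f^+(P[j])$. Symmetrically, let $j_i$ be the smallest $j$ with $f^-(P[i,j])=0$, if there is one. Then $\Delta_{i,j}=0$ for $j>j_i$, and $\sum_j\Delta_{i,j}=f^-(P[i])$. Call the at most $2m$ entries $(i_j,j)$ and $(i,j_i)$ \emph{terminal}. Every nonzero entry is either terminal or exceptional, and not both.

Suppose we know where the terminal entries are, and the sum of the exceptional entries in each row and column. Process the terminal entries by increasing $j-i$. Each is the longest nonzero entry of a row or column whose total is known, so running sums give its value in constant time. This yields $\sum\Delta_{i,j}$.

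We now compute this information for the columns; rows are symmetric. We have $f^+(P[i,j])>0$ exactly when $P[i,j-1]$ is right-special. This means that it is a suffix of some $\beta$ such that $\beta c$ is supermaximal for a letter $c$. So $i_j$ follows from Lemma~\ref{lem:zfast} on these $O(\chi)$ strings $\beta$ and one $LCS$ query.

In the same way we find the exceptional string $y$ that maximizes $\ell=LCS(y,P[1,j])$. The exceptional suffixes of $P[1,j]$ are the exceptional suffixes of $y$ of length at most $\ell$. Arrange the exceptional strings in a forest by the suffix relation, and store the sum of $\Delta$ from the root to each node. A binary search among the ancestors of $y$, with level-ancestor queries~\cite{Nav}, gives the sum for column $j$.

By Lemma~\ref{lem:exc}, all this needs $O(\chi)$ words and bookmarks, and $O(m)$ queries to Theorem~\ref{thm:book}.
\end{proof}

\subsection{Finding maximal exact matches}

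A MEM is a substring $P[i,j]$ that occurs in $T$ and cannot be extended in $P$, on either side, to a longer one that does. Algorithm~2 of~\cite{Suffixient} reports every MEM, with one occurrence, in $d\le m$ iterations. Each iteration performs two operations:
\begin{enumerate}
\item given a substring $\beta c$ of $P$ such that $\beta$ occurs in $T$, find the entry $x$ of the Suffixient Array that maximizes $LCS(\beta c,T[1,x])$, and this value;
\item compute the $LCP$ of a suffix of $P$ with $T[x+1,n]$, where $x=0$ if $c$ does not occur in $T$.
\end{enumerate}
As in~\cite{Suffixient}, we keep for each letter $c$ a z-fast trie on the prefixes $T[1,x-1]$ such that $x$ is an entry and $T[x]=c$. Querying it with $\beta$ finds the best $x$. What remains is one $LCS$ query at $x-1$ and one $LCP$ query at $x+1$. We bookmark these $O(\chi)$ positions and use Theorem~\ref{thm:book} in place of the grammar.

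Together with Lemma~\ref{lem:count}, Theorem~\ref{thm:locate}, and the bounds $\gamma\le\chi$~\cite{Suffixient} and $b=O(\chi)$~\cite{SB}, this gives:

\begin{theorem}\label{thm:chi}
Every text $T[1,n]$ has a self-index of $O(\chi)$ words which, given $P[1,m]$,
\begin{enumerate}
\item finds all MEMs in $O((m+d\log n)\log\log n)\subseteq O(m\log n\log\log n)$ time;
\item counts the occurrences of $P$ in $O(m\log n\log\log n)$ time; and
\item locates them in $O(m\log n\log\log n+\occ(P)\log n)$ time.
\end{enumerate}
The times are expected, and the answers are always correct.
\end{theorem}

\section{Future Work}

\paragraph{Faster random access}
The main question left open is whether $O(\gamma)$ words allow random access in polylogarithmic time. We know neither such a structure, even in $O(r)$ or $O(z)$ words, nor a lower bound that excludes it.

\paragraph{More queries in $O(\gamma)$ space}
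We locate all occurrences in $O(b)$ words, and we count and find MEMs in $O(\chi)$ words. Can these queries be answered equally fast in $O(\gamma)$ words?

\paragraph{Construction and locality}
Our structures can be built in expected polynomial time once the attractor or macro scheme is given, but we have not optimized this time. It would also be useful to remove the factor $\log\log n$, which comes only from Lemma~\ref{lem:perm}, and to recover the cache efficiency of the Suffixient Array.

\end{document}
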